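# NEAR-OPTIMAL VEHICLE ROUTING IN THE PLANE

Claude

*Autonomous unpublished manuscript*

Vehicles of capacity $k$ must serve $n$ customers in the Euclidean plane, using routes of least total length. For unit demands we give a polynomial-time approximation scheme valid for all $k$, by passing to a problem about flows of boundedly many commodities across lattice rectangles. For arbitrary unsplittable demands the same method gives approximation ratio $3/2+\varepsilon$, and $3/2$ cannot be lowered unless P = NP.

**1. Introduction.** A delivery problem asks for many long routes at once. In the standard model, which goes back to Dantzig and Ramser [8], there are $n$ customers and a depot in the plane. Each route leaves the depot, serves at most $k$ customers and returns, and the total length is to be minimized. For $k=n$ this is the traveling salesman problem, for which Arora [3] and Mitchell [16] found *polynomial-time approximation schemes*: for each fixed $\varepsilon>0$, a solution within a factor $1+\varepsilon$ of optimal is computed in polynomial time.

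Is there such a scheme when $k$ is part of the input? The question grew out of work of Haimovich and Rinnooy Kan [12] in 1985 and was pursued explicitly by Asano, Katoh, Tamaki and Tokuyama [4]. Schemes are known for $k\le 2^{(\log n)^{\delta(\varepsilon)}}$ [1] and for $k$ of order $n$ [4]. For general $k$, Das and Mathieu [9] obtained quasi-polynomial time, and the best running time known to us is $n^{f(\varepsilon)\log\log n}$, due to Sitters [18]. Our main result (Theorem 1) gives polynomial time.

To see the difficulty, recall that Arora's algorithm cuts a square recursively, through order $\log n$ levels, and tabulates the ways in which a solution can cross each cut. One can afford a relative error of order $1/\log n$ per level, so crossings can be confined to $p\asymp\log n$ points on each cut. A single tour can be made to use each point at most twice, which leaves $2^{O(p)}=n^{O(1)}$ possibilities. With many vehicles two things go wrong:

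(i) Each route has its own load to be remembered.

(ii) Even without loads, a volume of traffic has to be remembered at each of the $p$ points. Rounding these volumes separately to the required accuracy leaves $p^{\Theta(p)}=n^{\Theta(\log\log n)}$ possibilities.

We deal with both by adapting the method that Aldous [2] used to prove existence of a limit constant for optimal flow through a random lattice. He replaces individual routes by aggregate flows across squares, and then smooths the boundary data of those flows until few possibilities remain. He needs few enough for a union bound, and we need few enough to list.

*Plan of paper.* The results and method are described in Section 2. Section 3 reduces routing to a flow problem, and Section 4 solves the flow problem. Section 5 discusses limitations and related work.

**2. Results and notation.** We explain the method informally in Section 2.1. The routing results are stated in Section 2.3, and the result about flows on which they rest is stated in Section 2.4.

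2.1. *Methodology.* There are three steps, each with a counterpart in [2].

*Part* 1. As in [2], Section 3.1, a route is built from a coarse *skeleton*, whose steps are filled in with paths taken from local flows. In our setting boundedly many skeletons suffice. The paths filling a given step of a given skeleton form one commodity.

*Part* 2. We impose the capacity constraint only on the average over vehicles sharing a skeleton. In [2] passing to averages is justified by convexity and a law of large numbers. Here a deterministic balancing lemma does that job: the paths can be dealt out so that every vehicle has nearly the average load.

*Part* 3. As in [2], Section 4.3, we divide a boundary into blocks and reroute flow alongside it, so that the boundary data take values in a small set. Paths of one commodity are interchangeable, so we need not remember which entrance goes with which exit. We also round the *cumulative* volumes along a cut instead of the individual volumes. Cumulative volumes are monotone, and this brings the count in (ii) down to $n^{O(1)}$.

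2.2. *General notation.* An *instance* consists of a finite set of depots and $n$ customers, all at rational points of the plane, an integer capacity $k$, and integer demands $1\le d(x)\le k$. Customers may coincide. A *route* is a polygonal path from a depot to a depot, together with a set of customers on the path which it *serves*. The total demand of these customers is its *load*. A *solution* is a family of routes, each of load at most $k$, serving every customer exactly once. Write $\mathrm{OPT}$ for the least total length of a solution.

With one depot this is the classical problem. With several, the two ends of a route may differ.

Write $r(x)$ for the distance from $x$ to the nearest depot, and fix one nearest depot for each customer. We may assume that every route of an optimal solution serves someone, runs straight between successive customers, and has its ends at the nearest depots of its first and last customers. Customers with $r(x)=0$ are served for free and will be ignored.

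In proofs, $1/\varepsilon\ge8$ is a power of two. Constants in $O(\varepsilon)$ are absolute, and *bounded* means bounded in terms of $\varepsilon$ alone. To *guess* an object is to try all of polynomially many candidates and keep the best valid outcome. All algorithms are deterministic.

2.3. *The main theorems.*

THEOREM 1. *For each $\varepsilon>0$ there is a polynomial-time algorithm which, given an instance with unit demands and any capacity $k$, finds a solution of length at most $(1+\varepsilon)\mathrm{OPT}$.*

With unit demands we may take $k\le n$, so this is contained in part (i) of the next result.

THEOREM 2. *Fix $\varepsilon>0$. For arbitrary demands, one can find a solution of length at most:*

(i) *$(1+\varepsilon)\mathrm{OPT}$, in time polynomial in $k$ and the input size;*

(ii) *$(\frac32+\varepsilon)\mathrm{OPT}$, in time polynomial in the input size;*

(iii) *$(1+\varepsilon)\mathrm{OPT}+C(\varepsilon)\max_x r(x)$, in time polynomial in the input size, if there is one depot.*

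The constant in (ii) is optimal unless P = NP. Indeed, if all customers are at one point, then a ratio below $3/2$ decides whether two vehicles suffice, and so solves the NP-complete partition problem.

2.4. *Covering flows.* A *flow problem of order $q$* has the following data:

- a set $X$ of at most $n$ customers in the unit square;
- at most $q$ commodities $c$, each with terminals $a_c,b_c$ in the square, a volume $m_c\in\{1,\dots,n\}$ and a set $X_c\subset X$ of eligible customers;
- weight vectors $w(x,c)\in\{0,\dots,W\}^q$, and a box $\mathcal B\subset\mathbb Z^q$.

A *covering flow* assigns each $x\in X$ to a commodity $c(x)$ for which it is eligible, in such a way that
$$\sum_x w(x,c(x))\in\mathcal B.$$
It also provides, for each $c$, exactly $m_c$ polygonal paths from $a_c$ to $b_c$ which together visit all customers assigned to $c$. No constraint is put on the customers of any single path. The *length* of the flow is the total length of its paths.

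THEOREM 3. *Fix $q$ and $\varepsilon>0$. In time polynomial in $n$, $W$ and the input size, one can decide whether a flow problem of order $q$ has a covering flow and, if so, find one of length at most $(1+\varepsilon)\mathcal L^*+\varepsilon$, where $\mathcal L^*$ is the minimum length.*

By scaling, the same statement holds in a square of any bounded side.

2.5. *Outline of proof.* Lemma 4 splits an instance into pieces, in each of which the diameter and the distances to the depots are comparable. For such a piece, a good solution yields a good covering flow (Lemma 5). Conversely, a covering flow yields a solution, with an additional loss of boundedly many routes (Proposition 7). This loss matters only if the optimal solution has boundedly many routes, and then each route can be made a commodity of its own (Proposition 8). For Theorem 3 we move the flow onto a lattice, smooth it along every cut of a dissection (Proposition 11), and use dynamic programming.

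**3. Constructing routes from flows.** In this section we deduce Theorem 2 from Theorem 3. Except in Proposition 8(i), we divide demands by $k$, so that the capacity is 1.

3.1. *Localization.* Put $R=3^{1/\varepsilon}$ and $S=3R^2/\varepsilon$. Call an instance *local* if its customers and depots lie in a square of side $S$, and $r(x)\ge1$ for each customer. In a local instance every route serving someone has length at least 2.

LEMMA 4. *In polynomial time one can list partitions of the customers such that each part, with the nearest depots of its members, is a rescaled local instance. For at least one listed partition, the optima of the parts sum to at most $(1+6\varepsilon)\mathrm{OPT}$.*

PROOF. Take independent uniform $U,V\in[0,1)$ and set $j(x)=\lfloor\log_R r(x)-U\rfloor$. Then
$$R^{j(x)}\le r(x)<R^{j(x)+2}.$$
Partition the customers first by the value of $j$, and then by a square grid of side $R^{j+2}/\varepsilon$, shifted by $(V,V)$ times its side. Scaling a part by $R^{-j}$ makes it local.

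Let $x,y$ be consecutive customers on an optimal route, and write $r_0=\min(r(x),r(y))$. Since $r$ is 1-Lipschitz and $\ln R\ge1/\varepsilon$, the probability that $j(x)\ne j(y)$ is at most $\varepsilon|x-y|/r_0$. If $j(x)=j(y)$, the grid separates them with conditional probability at most $2\varepsilon|x-y|/r_0$.

Whenever they are separated, end the route at the nearest depot of $x$ and start a new one from the nearest depot of $y$. This adds
$$r(x)+r(y)-|x-y|\le2r_0.$$
The expected addition is thus at most $6\varepsilon|x-y|$, and the resulting routes solve the parts separately.

As $U$ varies, each $j(x)$ changes at most once. For fixed $U$, each customer changes grid square at most twice as $V$ varies. So there are $O(n^2)$ partitions, and they can be listed by comparing rational numbers. □

3.2. *Skeletons and plans.* Fix a local instance, and put
$$\delta=\varepsilon^2,\qquad T=\frac{2S}{\varepsilon\delta}.$$
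Let $\mathcal Z$ be a grid of mesh $\varepsilon\delta$ in the square, and write $[x]$ for a grid point nearest to $x$.

Call a customer *big* if its demand exceeds $\varepsilon$, and *small* otherwise. There are at most $\mathrm{OPT}/\varepsilon$ big customers. We treat them by the linear grouping device of [10]. For $z\in\mathcal Z$, list the $n_z$ big customers with $[x]=z$ in decreasing order of demand. Divide the list into consecutive groups of size $\lceil\varepsilon^2n_z/S\rceil$, the last possibly smaller. Give each member of a first group a private route. These routes have total length at most
$$3S\left(\frac{\varepsilon\,\mathrm{OPT}}S+|\mathcal Z|\right)=3\varepsilon\,\mathrm{OPT}+3S|\mathcal Z|.\tag{1}$$
Call the other groups *kinds*. A kind has a *location* $z$ and a *nominal demand*, the largest demand of its members. The number of kinds is bounded.

A *type* $\tau$ consists of:

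- a *skeleton* $(z_0,\dots,z_T)$ of grid points, with $|z_i-z_{i-1}|\le2\delta$ and with $z_0$ and $z_T$ each within $\delta$ of a depot;
- a list of at most $1/\varepsilon$ *seats*, each labeled by a kind located within $2\delta$ of some $z_i$, whose nominal demands sum to at most 1.

Its *room* $\rho_\tau$ is 1 minus that sum. The number of types is bounded. A *plan* specifies a number $m_\tau\in\{0,\dots,n\}$ of vehicles of each type, so that every kind has at least as many seats as members.

A plan determines a flow problem of bounded order on the small customers. For each $\tau$ with $m_\tau>0$ and each $1\le i\le T$, there is a commodity $(\tau,i)$ with terminals $z_{i-1},z_i$ and volume $m_\tau$. Customer $x$ is eligible for it if
$$|x-z_i|\le2\delta\quad\text{and}\quad d(x)\le\rho_\tau.$$
Its weight is then $\lfloor nTd(x)/\rho_\tau\rfloor$ in coordinate $\tau$ and zero in the other coordinates. We require the total in coordinate $\tau$ to be at most $nTm_\tau$. Thus $W=nT$. Rounding loses less than 1 per customer, so in any covering flow
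$$\text{total demand assigned to type }\tau\ \le\ (1+1/T)\,\rho_\tau m_\tau.\tag{2}$$

LEMMA 5. *Some plan has $\sum_\tau m_\tau\le\mathrm{OPT}$ and admits a covering flow of length at most $(1+O(\varepsilon))\mathrm{OPT}$.*

PROOF. Follow each optimal route, and start a new route at any customer whose distance along it from the current first customer exceeds $S/\varepsilon$. Each break costs at most $3S$ and can be charged to its own stretch of length $S/\varepsilon$. The total length is now at most $(1+3\varepsilon)\mathrm{OPT}$, so there are at most $\min(n,\mathrm{OPT})$ routes. Each has length at most $S/\varepsilon+3S\le T\delta$.

Consider one such route, of length $\ell$. Let $y_i$ be its point at arc length $\min(i\delta,\ell)$, and put $z_i=[y_i]$. Extend the stretch from $y_{i-1}$ to $y_i$ to a path from $z_{i-1}$ to $z_i$, using the trivial path when the stretch has length zero. This adds at most $2\varepsilon\delta(\ell/\delta+1)\le4\varepsilon\ell$.

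For each big customer on the route, create a seat for the *next* group in its list, if there is one. The nominal demand of the seat is at most the demand of that customer. So we obtain a type whose room is at least the small load of the route. Since no group is larger than its predecessor, the types of all the routes form a plan. Assigning each small customer to a stretch of positive length on which it was served gives the covering flow. □

3.3. *The basic construction.* We now go in the opposite direction, starting with the balancing lemma.

LEMMA 6. *Given an $m\times T$ array of nonnegative numbers, one can in polynomial time permute the entries within each column so that every row sum, less the largest entry of that row, is at most the average row sum.*

PROOF. Insert the columns one at a time, giving larger entries to rows with smaller current sums. We claim that at every stage, for all rows $u,v$,
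$$\operatorname{sum}(u)-\max(u)\le\operatorname{sum}(v).$$
If $\operatorname{sum}(u)\le\operatorname{sum}(v)$ before an insertion, then the new left side is at most the old $\operatorname{sum}(u)$, and the claim persists. Otherwise $u$ receives no more than $v$, and again it persists. Finally take $v$ to be the row of least sum. □

PROPOSITION 7. *For a local instance one can find in polynomial time a solution of length at most $(1+O(\varepsilon))\mathrm{OPT}+C_0$, where $C_0$ is bounded.*

PROOF. Guess the plan of Lemma 5 and apply Theorem 3. Fix a type $\tau$ with $m=m_\tau>0$ and room $\rho$. Call the paths of its commodities *legs*, and let $\mathcal L_\tau$ be their total length. Attach each customer assigned to one of these commodities to one visit by one of that commodity's legs. We build routes in four steps.

*Step* 1. Apply Lemma 6 to the loads of the legs, with one column for each commodity $(\tau,i)$. The legs in a row join up to form the path of one vehicle from $z_0$ to $z_T$. By (2), its load without its heaviest leg is at most $(1+1/T)\rho$. Without its two heaviest legs the load is therefore at most
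$$\Big(1-\frac1{T-1}\Big)\Big(1+\frac1T\Big)\rho\le\rho.$$
Set those two legs aside and let the vehicle use straight segments instead. This adds length at most $4\delta m$ in all.

*Step* 2. Divide the customers on each leg set aside into consecutive runs of load at most $2\varepsilon$, all but the last having load at least $\varepsilon$. By (2) there are at most $2m+2m/\varepsilon$ runs. For a run on a leg of $(\tau,i)$, join the two ends of its stretch to $z_i$, making a loop. By eligibility this adds at most $4\delta$ per run, hence $O(\varepsilon m)$ in all.

*Step* 3. Each of the $m$ vehicles passes through every $z_i$, so can traverse any loop. Give loops to vehicles for as long as this is possible with small loads at most $\rho$. If a loop remains, then every vehicle has small load above $\rho-2\varepsilon$. By (2), the remaining loops then have total load at most $m/T+2\varepsilon m\le3\varepsilon m$.

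Pack these loops greedily into new vehicles, which have no seats and follow the skeleton along straight segments. Every new vehicle but the last gets load above $1/2$, so there are at most $6\varepsilon m+1$ of them. The length of the skeleton is at most $\min(\mathcal L_\tau/m,\,2T\delta)$. This step therefore adds at most $6\varepsilon\mathcal L_\tau+2T\delta$.

*Step* 4. Join both ends of each vehicle's path to depots, adding at most $2\delta$ per vehicle. Put the members of each kind into seats of that kind, and serve each by a detour of length at most $6\delta$. The detours add at most $6\varepsilon$ per vehicle.

All loads are now at most 1. The routes arising from $\tau$ have total length at most
$$(1+6\varepsilon)\mathcal L_\tau+O(\varepsilon m_\tau)+2(T+1)\delta.$$
Sum over the boundedly many types, add (1), and use Lemma 5. □

3.4. *The case of few routes.*

PROPOSITION 8. *Suppose a local instance has an optimal solution with a bounded number $m$ of routes. Then one can find a solution of length at most:*

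(i) *$(1+O(\varepsilon))\mathrm{OPT}$, in time polynomial in $k$ and the input size;*

(ii) *$(\frac32+O(\varepsilon))\mathrm{OPT}$, in time polynomial in the input size.*

PROOF. Guess $m$ and the end depots of the optimal routes. Make each route $u$ a commodity of volume 1. For (i), give a customer assigned to $u$ its integer demand as weight in coordinate $u$, bound each coordinate by $k$, and apply Theorem 3.

For (ii) we shall compute routes with nearly correct loads and then repair them. Call a customer *heavy* if its demand exceeds $1/(2m)$, and *light* otherwise. There are at most $2m^2$ heavy customers. Guess their optimal routes and make them eligible for those routes only, with weight zero.

Partition the square into a bounded number $K$ of *zones* $\sigma$ of diameter at most $\varepsilon$, and put $\zeta=\varepsilon/(8m^2K)$. Let $y_{u\sigma}$ be the total demand of the light customers in $\sigma$ served by optimal route $u$. Guess the largest demand $s_{u\sigma}$ among these customers, taking $s_{u\sigma}=0$ if there are none. Make a light customer $x\in\sigma$ eligible for $u$ when $d(x)\le s_{u\sigma}$, with weight $\lfloor nd(x)/(\zeta s_{u\sigma})\rfloor$ in coordinate $(u,\sigma)$. Guess the total weight vector of the optimal solution and prescribe it exactly.

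Theorem 3 gives routes of total length at most $(1+O(\varepsilon))\mathrm{OPT}$, whose corresponding loads $y'_{u\sigma}$ satisfy
$$|y'_{u\sigma}-y_{u\sigma}|\le\zeta s_{u\sigma}\le\zeta y_{u\sigma}.\tag{3}$$
Because $\sum_uy'_{u\sigma}=\sum_uy_{u\sigma}$, we also have
$$|y'_{u\sigma}-y_{u\sigma}|\le\zeta\sum_{v\ne u}y_{v\sigma}.\tag{4}$$
Define
$$\omega_{uv}=\max_\sigma\min(y_{u\sigma},y_{v\sigma}),\qquad\omega_u=\max_{v\ne u}\omega_{uv}\le1,$$
with $\omega_u=0$ if $m=1$. Together (3) and (4) give $|y'_{u\sigma}-y_{u\sigma}|\le\zeta m\omega_u$. So computed route $u$ exceeds its capacity by at most
$$e_u:=\zeta mK\omega_u=\frac{\varepsilon\omega_u}{8m}.$$

Consider the graph on the routes whose edges are the pairs with $\omega_{uv}>0$, and take a spanning forest of maximum $\omega$-weight. At each $u$ with $\omega_u>0$ this forest has an edge of weight $\omega_u$. Color the forest properly with two colors, and choose the color whose computed routes have the smaller total length. Send a second vehicle along each route $v$ of that color. This multiplies the total length by at most $3/2$.

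Move light customers from $v$ to its second vehicle until $v$ is within capacity. This is possible because the heavy customers of $v$ fit, and it moves load at most $e_v+1/(2m)\le1/m$.

Now let $u$ have the other color, with $\omega_u>0$. Choose a forest neighbor $v$ and a zone $\sigma$ with $\min(y_{u\sigma},y_{v\sigma})=\omega_u$. By (3), route $v$ visits $\sigma$, and
$$y'_{u\sigma}\ge\omega_u/2\ge4e_u/\varepsilon.$$
If some light customer of $u$ in $\sigma$ has demand at least $e_u$, select it. Otherwise those customers, taken in route order, contain at least $1/\varepsilon$ disjoint consecutive runs with loads in $[e_u,2e_u)$. In that case select a run spanning at most a fraction $\varepsilon$ of the length of $u$. Either way, the selected load lies between $e_u$ and $1/(2m)$.

Transfer the selected customers to the second vehicle of $v$. The detour has length at most $2\varepsilon+\varepsilon\operatorname{length}(u)\le2\varepsilon\operatorname{length}(u)$.

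Every original route is now within capacity. A second vehicle has received at most $1/m$ from each of at most $m$ routes, so it is within capacity too. □

3.5. *Completing the reduction.*

PROOF OF THEOREM 2. Consider a local instance. If $\mathrm{OPT}\ge C_0/\varepsilon$, Proposition 7 gives ratio $1+O(\varepsilon)$. Otherwise an optimal solution has at most $C_0/\varepsilon$ routes, and Proposition 8 applies. Run both algorithms on each part of each partition in Lemma 4, and keep the best solution. After replacing $\varepsilon$ by a constant fraction of itself, this proves (i) and (ii).

For (iii), use Proposition 7 alone. With one depot, the customers having a given value of $j$ in the proof of Lemma 4 lie in a disc of radius $R^{j+2}$, and so form at most four parts. Each contributes additive error $C_0R^j$, where $R^j\le\max_xr(x)$. These errors sum to at most $8C_0\max_xr(x)$. □

**4. Computing covering flows.** In this section we prove Theorem 3. The algorithm will output only valid covering flows, so in analyzing it we may assume that one exists.

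4.1. *Passing to a lattice.* Let $L$ be the least power of two with $L\ge qn/\varepsilon$, and dilate the unit square to $[0,L]^2$. The lines of the integer lattice divide the plane into unit *cells*. Move each customer and terminal to the center of a cell of $[0,L]^2$ containing it.

An optimal flow can be taken to consist of at most $2qn$ segments joining customers and terminals. After the move its length $\Lambda$ satisfies
$$\Lambda\le L\mathcal L^*+O(\varepsilon L),\qquad\Lambda=O(qnL).\tag{5}$$
Conversely, any covering flow for the moved problem gives one for the unmoved problem at extra cost $O(qn)=O(\varepsilon L)$.

Put $g=1/\varepsilon$. Divide each side of each cell into $g$ equal intervals, and call their midpoints *gates*. Within each cell, draw the segments from the center to the gates, and those between gates on different sides. Make every intersection a vertex. This gives a periodic plane graph $\Gamma$. Each edge belongs to one cell, each cell has boundedly many edges, and cells share only gates.

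A walk in $\Gamma$ makes a *crossing* when it arrives at a gate from one cell and leaves into the other.

LEMMA 9. *There is a covering flow made of walks in $\Gamma$, within $[0,L]^2$, with length at most $(1+2\varepsilon)\Lambda$ and at most $2\Lambda$ crossings.*

PROOF. A segment of length $t$ between cell centers meets at most $2t$ lattice lines. Move each meeting point to the nearest gate on the same cell side, treating a passage through a corner as two successive meetings. Each point moves at most $\varepsilon/2$, and so adds length at most $\varepsilon$. □

4.2. *The dissection.* For $s\in\{0,\dots,L-1\}$, start from the *root* square $[-s,2L-s]^2$. Bisect it vertically, bisect both halves horizontally, and continue alternately down to cells. The bisecting segments are the *cuts*. They have depths $0\le i<H$, where $H=2\log_2(2L)$, and a cut of depth $i$ has length
$$\ell_i=2L/2^{\lceil i/2\rceil}.$$
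For uniform random $s$, a given lattice line carries cuts of depth $i$ with probability at most $2/\ell_i$.

Let $Y_i^0$ be $\ell_i$ times the number of crossings that the flow of Lemma 9 makes on cuts of depth $i$. Then $\mathbb EY_i^0\le4\Lambda$. So we can guess an $s$ for which
$$\sum_iY_i^0\le4H\Lambda.\tag{6}$$

Let $p$ be the least power of two with $p\ge H/\varepsilon^2$. For fixed $q$ and $\varepsilon$ we have $p=O(\log n)$. Divide a cut of length $\ell$ into $\beta=\min(p,g\ell)$ equal *blocks*, and call the first gate in each block its *portal*.

4.3. *Smoothing along a cut.* Fix a cut, a commodity and one of the two directions of crossing. Let $A_j$ count the corresponding crossings in the first $j$ blocks, so that
$$0=A_0\le A_1\le\dots\le A_\beta=F.$$
Call these crossings *smooth* if they all occur at portals and $A_1,\dots,A_{\beta-1}$ are multiples of $\lceil F/p\rceil$. The case $F=0$ counts as smooth. For $F>0$, dividing by $\lceil F/p\rceil$ gives a nondecreasing sequence of fewer than $p$ integers in $[0,p]$. Hence
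$$\text{for each }F\text{ there are at most }\binom{2p}{p}\le4^p\text{ smooth patterns.}\tag{7}$$

The next lemma bounds both the length added by smoothing and the crossings that it creates on deeper cuts.

LEMMA 10. *The $F$ crossings of one commodity, in one direction, on a cut of depth $i$ can be made smooth by inserting closed detours into the walks, in such a way that:*

(i) *the added length is at most $12gF\ell_i/p$;*

(ii) *for each $j>i$, at most $8F\ell_i/(p\ell_j)$ crossings are added on cuts of depth $j$;*

(iii) *there is no other change to the crossings on cuts of depth at most $i$.*

PROOF. Suppose $F>0$. Write $\ell=\ell_i$ and $B=\lceil F/p\rceil$. Put $A'_j=B\lfloor A_j/B\rfloor$ for $j<\beta$, and $A'_\beta=F$. Number the crossings in order along the cut. Move the $t$th crossing to the portal of the block $j$ for which $A'_{j-1}<t\le A'_j$. The result is smooth, and the number of crossings moved past the boundary between blocks $j$ and $j+1$ is
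$$A_j-A'_j\le B-1\le F/p.\tag{8}$$

To move a crossing from gate $v$ to a different gate $v'$, insert the following detour at $v$. Travel to $v'$ through the centers of the cells bordering the cut on the side of arrival. Cross at $v'$, and return to $v$ in the same way on the other side. The walk no longer crosses at $v$. If $\nu$ lattice lines perpendicular to the cut separate $v$ from $v'$, the detour has length at most $4+4\nu$. It crosses each of those lines twice, inside the rectangle being bisected, and its only other crossing is at $v'$. This proves (iii).

Let $\lambda\ge1$ be a power of two. Mark the interior points of the cut whose distance from its end is a multiple of $\lambda$. We claim that
$$\sum_{\text{moves}}\#\{\text{marked points passed}\}\le\frac{2F\ell}{p\lambda}.\tag{9}$$
If $\lambda$ is at least the block length, the marked points are block boundaries. There are at most $\ell/\lambda$ of them, so (8) gives the claim. Otherwise the block length exceeds 1, so $\beta=p$. A move past $h$ block boundaries then passes at most $(h+1)\ell/(p\lambda)$ marked points. There are at most $F$ moves, and their values of $h$ sum to at most $F$ by (8). This proves (9).

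Next, the number of crossings actually moved is at most $gF\ell/p$. If $\beta=p$, this holds because $p\le g\ell$. If $\beta=g\ell$, each block has a single gate, so every move passes a block boundary and (8) applies. Combining this bound with (9) for $\lambda=1$ gives (i).

Finally, perpendicular cuts of depth $j$ meet our cut at multiples of $\lambda=\max(1,\ell_j/2)$. Each passage of such a point creates at most two crossings on them, so (9) gives (ii). □

PROPOSITION 11. *There is a covering flow in $\Gamma$, within the root square, of length at most $(1+O(\varepsilon))\Lambda$, whose crossings are smooth for every cut, commodity and direction.*

PROOF. Start with the flow of Lemma 9, and apply Lemma 10 to every cut, commodity and direction, in increasing order of depth. Inserting closed detours preserves the property of being a covering flow. By (iii), crossings once smoothed stay smooth.

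Let $Y_i$ be $\ell_i$ times the number of crossings on cuts of depth $i$ at the time that depth is reached. By (ii),
$$Y_j\le Y_j^0+\frac8p\sum_{i<j}Y_i.$$
Sum over $j$ and use $8H/p\le1/2$ and (6) to get $\sum_iY_i\le8H\Lambda$. By (i), the total added length is at most $96gH\Lambda/p\le96\varepsilon\Lambda$. □

4.4. *Completing the proof.* By (5), the walks of Proposition 11 have at most $N$ edges in total, counted with multiplicity, where $N$ is a bounded multiple of $qnL$.

Split every gate on a cut, other than a portal, into two vertices, one for each adjacent cell. Call the resulting graph $\Gamma'$. The smooth walks are walks in $\Gamma'$. Also $\Gamma'$ is a plane graph, as one sees by drawing the two copies of a gate slightly inside their cells.

Let $Q$ be a rectangle of the dissection. Each side of $Q$ lies within one cut or on the boundary of the root. So $Q$ has at most $4p$ *boundary portals*, and the root has none.

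A *partial flow* in $Q$ assigns the customers in $Q$ to commodities for which they are eligible, and specifies for each commodity $c$ a multiset of directed edges of $\Gamma'$ in $Q$. Let $G_c$ be the graph formed by these edges, together with the vertices in $Q$ holding a terminal of $c$ or a customer assigned to $c$. Call the partial flow *admissible* if, for each $c$:

(a) at every vertex $v$ in $Q$ other than a boundary portal, out-degree minus in-degree equals $m_c(1_{v=a_c}-1_{v=b_c})$;

(b) every component of $G_c$, ignoring directions, contains $a_c$ or a boundary portal;

(c) on each side of $Q$ lying in a cut, the vector of net outflows at the portals is the restriction of a difference of two smooth patterns on that cut, each with $F\le N$.

The *signature* of a partial flow records its total weight vector and, for each $c$:

- the net outflow at each boundary portal;
- the set of boundary portals belonging to $G_c$, and its partition according to components;
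- the class of this partition, if any, whose component contains $a_c$.

LEMMA 12. *The admissible partial flows in $Q$ have at most $(nW+1)^q\big((N+1)^8\,2^{O(p)}\big)^q$ signatures.*

PROOF. There are at most $(nW+1)^q$ weight vectors. For each commodity, (7) and (c) allow at most $((N+1)4^p)^8$ vectors of net outflows. Disjoint connected subgraphs of a plane graph in a rectangle cannot interlace on its boundary, so the partition is noncrossing. Noncrossing partitions are counted by Catalan numbers. Hence there are at most $2^{4p}\,4^{4p}\,(4p+1)$ choices for the set, the partition and the distinguished class. □

Since $p=O(\log n)$, this bound is polynomial in $n$ and $W$. The vectors allowed by (c) can likewise be listed in polynomial time.

PROOF OF THEOREM 3. For purposes of computation, replace the boundedly many different edge lengths of $\Gamma$ by rationals within a factor $1+\varepsilon$. Working upward through the dissection, we build for each rectangle a table holding at most one admissible partial flow per signature.

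For a cell, try all edge multiplicities up to $N$. All its customers are at the center, so their assignment matters only through the set of commodities used and the total weight vector. The attainable pairs, with one assignment for each, are found by adding the customers one at a time. Keep a shortest admissible partial flow for each signature.

For a larger rectangle, form the union of each pair of entries from the tables of its two halves. Discard inadmissible unions, and again keep a shortest for each signature. By Lemma 12, all this takes polynomial time.

The admissibility and signature of a union depend only on the two signatures. Indeed, (a) asks that net outflows cancel at the portals of the common cut. For (b), and for the new partition, one merges classes that share such a portal. Condition (c) concerns only recorded outflows, and weights add.

The flow of Proposition 11 restricts to an admissible partial flow in every rectangle. By induction, each table contains an entry with the same signature as this restriction and no greater length. So the root table has an entry with weight vector in $\mathcal B$ and length at most $(1+O(\varepsilon))\Lambda$. Take a shortest entry with weight vector in $\mathcal B$.

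At the root, (b) says that each $G_c$ is connected. Add $m_c$ artificial arcs from $b_c$ to $a_c$. By (a) the resulting directed multigraph has an Euler circuit. Deleting the artificial arcs from the circuit leaves $m_c$ walks from $a_c$ to $b_c$, which together visit all customers assigned to $c$. Thus we have a covering flow.

Move the customers and terminals back and undo the dilation. By (5) the length is at most $(1+O(\varepsilon))\mathcal L^*+O(\varepsilon)$. Replacing $\varepsilon$ by a constant fraction of itself gives the theorem. □

**5. Discussion.** The first comments concern the scope of the results, and the later ones their relation to earlier work.

1. The algorithm is not practical. The exponent in its running time involves the number of types, which is doubly exponential in $1/\varepsilon$. We do not know whether time $f(\varepsilon)n^{O(1)}$ is possible.

2. The arguments of Section 3 are not special to the plane, but Lemma 12 is. In $\mathbb R^d$ a cut would need order $(\log n)^{d-1}$ portals, and our count would no longer be polynomial. We have not obtained Theorem 1 for $d\ge3$.

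3. With several depots we allow a route to end at a different depot from the one where it began. This is used when routes are broken in Lemmas 4 and 5. We make no claim for several depots when each vehicle must return to its own.

4. The closest earlier work is that of Sitters [18]. He reduces the unit-demand problem to an uncapacitated problem of covering points by a prescribed number of paths, and approximates that problem in time $n^{f(\varepsilon)\log\log n}$. The strategy of passing to such a path problem is thus his. Section 3 is a self-contained reduction of this kind that also handles unequal demands. The step that gives polynomial time is the smoothing in Section 4.3.

5. For unit demands and unrestricted $k$, the best polynomial-time ratio in the plane previously known to us was slightly below 2, by Blauth, Traub and Vygen [7]. For uniform random customers it was 1.55, by Nie and Zhou [17]. Jayaprakash and Salavatipour [13] gave quasi-polynomial schemes for several further classes of metric, and Mathieu and Zhou [14] gave a polynomial scheme for trees.

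6. For unequal demands in the plane, Theorem 2(ii) improves the ratio $2+\varepsilon$ of Grandoni, Mathieu and Zhou [11], who also use linear grouping for big customers. The ratio $3/2+\varepsilon$ was known for trees [15]. Parts (i) and (iii) show that, with one depot, the obstruction to ratio $1+\varepsilon$ needs both very large integers and an optimum comparable to $\max_xr(x)$.

7. Several tools are borrowed. The shifted dissection, portals and noncrossing boundary states come from Arora [3]. Separating customers by their distance from the depot appears in [1]. Lemma 6 is a simple case of allocation that is envy-free up to one item under cardinality constraints, as in Biswas and Barman [6]. The count (7) is a discrete form of the classical fact that bounded monotone functions have $L^1$ metric entropy of order $1/\eta$ at accuracy $\eta$; see Birman and Solomjak [5]. It takes the place of the entry-by-entry count of smoothed transportation measures in [2], equation (31).
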